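# Thin obstacles without convexity, and optimal regularity for the gradient degenerate Neumann problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the fully nonlinear thin obstacle problem are $C^{1,\alpha}$ on each side of the obstacle for every uniformly elliptic operator. Earlier results require a convex operator. We also allow oblique Signorini conditions, $C^{1,\alpha}$ obstacles and $C^{1,\alpha}$ hypersurfaces. The main step is an estimate for boundary conditions that may fail at one tangential slope. Combining it with a frequency formula for the gradient, we prove the optimal $C^{1,1/2}$ estimate for the gradient degenerate Neumann problem in all dimensions, which Feldman and Huang left open.

## 1. Introduction

Let $n\ge2$ and write $x=(x',t)\in\mathbb R^{n-1}\times\mathbb R$. We use $D$ for the full gradient and $\nabla$ for the gradient in $x'$. Let $M^\pm$ be the Pucci operators with constants $0<\lambda\le\Lambda$. We call $F$ *elliptic* if
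$$F(0)=0,\qquad M^-(X-Y)\le F(X)-F(Y)\le M^+(X-Y).$$
Equations are understood in the viscosity sense. A constant is *universal* if it depends only on $n,\lambda,\Lambda$.

### 1.1. The thin obstacle problem

Let $\Gamma=\{t=\gamma(x')\}\cap B_1$ with $\gamma(0)=0$, and let $\Omega^\pm=\{\pm(t-\gamma(x'))>0\}\cap B_1$. The *two-sided* problem, for $u\in C(B_1)$, is
$$\begin{cases}u\ge\varphi&\text{on }\Gamma,\\ F(D^2u,x)\le f&\text{in }B_1,\\ F(D^2u,x)=f&\text{in }B_1\setminus\{x\in\Gamma:u=\varphi\}.\end{cases}\tag{1}$$
The *one-sided* (oblique Signorini) problem, for $u\in C(\Omega^+\cup\Gamma)$, is
$$F(D^2u,x)=f\ \text{ in }\Omega^+,\qquad \max\{\beta\cdot Du-g,\ \varphi-u\}=0\ \text{ on }\Gamma.\tag{2}$$
Here $|\beta|\le1$ and $\beta\cdot\nu\ge\beta_0>0$, where $\nu$ is the inner unit normal. The boundary condition means that $u\ge\varphi$ and $\beta\cdot Du\le g$ on $\Gamma$, and that $\beta\cdot Du\ge g$ where $u>\varphi$. We use the relaxed sense of [CIL, §7]: a test function must satisfy the boundary inequality or the corresponding interior one.

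**Previous results.** For the Laplacian, $C^{1,\alpha}$ regularity is due to Caffarelli [C], and the optimal $C^{1,1/2}$ regularity to Athanasopoulos and Caffarelli [AC]. For quasilinear variational problems see [AM, AAS].

Milakis and Silvestre [MS2] proved $C^{1,\alpha}$ regularity for **convex** $F$ under a symmetry assumption. Fernández-Real [F] removed the symmetry, for convex $F$, flat $\Gamma$ and $\varphi\in C^{1,1}$. Still for convex $F$, Ros-Oton and Serra [RS] studied the free boundary, and Colombo, Fernández-Real and Ros-Oton [CFR] established the optimal regularity.

This fully nonlinear theory starts from tangential semiconvexity of $u$, whose proof uses the convexity of $F$. To my knowledge, even $C^1$ regularity was unknown for general operators, such as Isaacs operators.

**Theorem 1.** *There is $\alpha_1>0$, depending only on $n,\lambda,\Lambda$, and on $\beta_0$ in case (2), with the following property. Let $0<\alpha<\alpha_1$. Suppose each $F(\cdot,x)$ is elliptic and*
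$$|F(X,x)-F(X,y)|\le\omega_F(|x-y|)\,|X|$$
*for a modulus of continuity $\omega_F$. Let $f$ be bounded and continuous, $\gamma,\varphi\in C^{1,\alpha}$, and $\beta,g\in C^\alpha$. Then every bounded solution of (1) or (2) satisfies*
$$\|u\|_{C^{1,\alpha}(\overline{\Omega^\pm}\cap B_{1/2})}\le C\big(\|u\|_\infty+\|f\|_\infty+\|\varphi\|_{C^{1,\alpha}}+\|g\|_{C^\alpha}\big).$$
*In case (1) omit $g$; in case (2) take only the sign $+$. The constant $C$ depends only on $n,\lambda,\Lambda,\alpha,\omega_F,\|\gamma\|_{C^{1,\alpha}}$, and in case (2) on $\beta_0,\|\beta\|_{C^\alpha}$.*

We do not identify the best exponent, but it can be arbitrarily small. For $0<a<1$, the function $-r^{1+a}\sin((1+a)(\pi-\vartheta))$, in polar coordinates on the half-plane, solves (2) for the Laplacian with zero data and $\beta=(\cos a\pi,\sin a\pi)$.

### 1.2. Conditions with one exceptional slope

We treat two settings together. Put $Q_r=B'_r\times[0,r)$ in the one-sided setting and $Q_r=B_r'\times(-r,r)$ in the two-sided setting. Let $T_r=B'_r\times\{0\}$ and $Q_r^\pm=Q_r\cap\{\pm t\ge0\}$. Statements about $Q_r^-$ apply only in the two-sided setting. Translates are written $Q_r(x_0)$.

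**Definition.** Let $q\in\mathbb R^{n-1}$. A function $u\in C(Q_r)$ belongs to $\mathcal D_q(Q_r)$ if, for some elliptic $F$, we have $F(D^2u)=0$ in $Q_r\setminus T_r$ and the following holds. Whenever $\psi\in C^2$ touches $u$ locally from above (below) in $Q_r$ at $x\in T_r$, **and $\nabla\psi(x)\ne q$**, then

- $\psi_t(x)\ge0$ ($\le0$) in the one-sided setting;
- $F(D^2\psi(x))\ge0$ ($\le0$) in the two-sided setting.

Taking suprema over $(x',t),(y',t)\in Q$, define
$$\operatorname{osc}'(u;Q)=\sup|u(x',t)-u(y',t)|,\qquad \operatorname{Lip}'(u;Q)=\sup\frac{|u(x',t)-u(y',t)|}{|x'-y'|}.$$

**Theorem 2.** *There are universal $\alpha_0>0$ and $C$, independent of $q$, such that every bounded $u\in\mathcal D_q(Q_1)$ satisfies*
$$[Du]_{C^{\alpha_0}(Q^\pm_{1/2})}\le C\operatorname{osc}'(u;Q_1),\qquad \|u\|_{C^{1,\alpha_0}(Q^\pm_{1/2})}\le C\|u\|_{L^\infty(Q_1)}.$$

Feldman and Huang [FH] introduced the gradient degenerate Neumann problem
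$$\Delta u=0\ \text{ in }\{t>0\},\qquad\min\{u_t,|\nabla u|\}=0\ \text{ on }\{t=0\},\tag{3}$$
which arises from the homogenization of Bernoulli free boundaries. They proved $C^{1,1/2}$ regularity for $n=2$. For $n\ge3$ they proved it assuming that $u$ takes finitely many values on the contact set $\{u_t>0\}$, with a constant depending on the gaps between those values. Without that assumption they obtained Lipschitz continuity and left differentiability open. We remove the assumption, and also the sign condition on $u_t$.

**Theorem 3.** *In the one-sided setting, let $u\in\mathcal D_0(Q_1)$ be bounded and harmonic in $\{t>0\}$. This includes every bounded viscosity solution of (3). Then*
$$\|u\|_{C^{1,1/2}(Q_{1/2})}\le C(n)\|u\|_{L^\infty(Q_1)}.$$

The solution $-\operatorname{Re}(x_1+it)^{3/2}$ of (3) shows that the exponent is optimal.

### 1.3. Method and credits

Parts of our argument resemble that of Li and Zhang [LZ] for oblique problems, which builds on [LT, MS1]. They control tangential increments with a barrier in a thin cylinder and recover full regularity from tangential regularity. Following them, we perturb to curved boundaries without flattening them.

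In our problems the increments $u(\cdot+h)-u$ do not solve a boundary value problem, and $\mathcal D_q$ has no comparison principle. However, if one also maximizes over the increment $h$, the barrier argument only meets test functions with nonzero tangential slope. It therefore applies in $\mathcal D_0$. We obtain an alternative: either the tangential gradient shrinks, or it stays away from the exceptional slope.

Such alternatives are classical for the $p$-Laplacian; see [E], and [AM] for its thin obstacle problem. The Lipschitz estimate uses the Ishii–Lions method [IL], as do [IS, FH].

For Theorem 3 we apply Almgren's frequency to $Du$ rather than to $u$. This is in the spirit of harmonic maps into singular cones [CL]. The classification of blow-ups uses the Alt–Caffarelli–Friedman formula, as is customary for the Signorini problem, and Lewy's device of squaring the complex gradient.

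## 2. Preliminaries

We use the theorem of sums and the stability of half-relaxed limits [CIL, Theorem 3.2 and §6]. From [CC, Chapters 4, 5 and 8] we use the interior Hölder estimate, the Harnack inequality, and the following two facts.

- Under the hypotheses of Theorem 1 on $F$ and $f$, solutions of $F(D^2u,x)=f$ satisfy interior $C^{1,\alpha}$ estimates for every $\alpha<\bar\alpha$, where $\bar\alpha\in(0,1)$ is universal.
- Directional derivatives of a solution of $F(D^2u)=0$ belong to the Pucci class.

We also record four elementary observations.

**(O1) Scaling.** If $u\in\mathcal D_q$, then $-u\in\mathcal D_{-q}$. For $A,r>0$, the function $(u(rx)-a-rp\cdot x')/(Ar)$ belongs to $\mathcal D_{(q-p)/A}$. The ellipticity constants do not change.

**(O2) Relaxed Neumann conditions.** On a flat boundary the relaxed condition implies the strong one, also for semicontinuous functions. Indeed, suppose $\psi$ touches from above with $\psi_t<0$. For small $\varepsilon$ and large $N$, the function $\psi+\varepsilon t-Nt^2$ still touches locally, has the same tangential slope, and violates both inequalities. In particular, solutions of (3) in the sense of [FH] belong to $\mathcal D_0$.

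**(O3) Affine obstacles.** Consider (1) or (2) with $F=F(X)$, $\gamma=f=g=0$, $\beta=e_n$, and an affine obstacle $\ell(x')$. Its solutions belong to $\mathcal D_{\nabla\ell}$. Indeed, if $\psi$ touches from above at a contact point, then $\psi(\cdot,0)-\ell$ has a local minimum there, so $\nabla\psi=\nabla\ell$.

**(O4) Patching.** Let $u$ solve the equation on one side $\Omega$ of a Lipschitz graph, and let $\alpha<\bar\alpha$. Suppose that for each $x_0$ on the graph and each $r\le r_0$, $u$ is within $Kr^{1+\alpha}$ of an affine function on $\Omega\cap B_r(x_0)$. Then $u$ is locally $C^{1,\alpha}$ up to the graph, with norm at most $C(K+\|u\|_\infty+\|f\|_\infty)$.

To see this, take a point at small distance $R$ from the graph. Affine approximation at radii $r\ge R/2$ is inherited from a nearest point of the graph. At smaller radii it follows from the interior estimate, applied to $u$ minus the approximation at scale $2R$. Campanato's characterization of $C^{1,\alpha}$ then gives the claim.

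**The barrier.** Fix a universal $d\in(0,1/4]$ with $\lambda/(2d^2)>2\Lambda(n-1)$, and set
$$\chi(x)=\tfrac14(1+t/d)^2-|x'|^2\qquad\text{on }\ \Pi=\{x\in Q_2:\ |x'|\le1,\ |t|\le d\}.$$
This is a variant of the barrier in the boundary Harnack inequality of [LZ]. It satisfies
$$\begin{gathered}M^-(D^2\chi)>0,\qquad\chi_t(\cdot,0)>0,\qquad\chi\le1,\\ \chi\le0\ \text{ where }|x'|=1\text{ or }t=-d,\qquad\chi\ge\tfrac1{32}\ \text{ in }Q_{d/2}.\end{gathered}\tag{4}$$

## 3. Proof of Theorem 2

The first lemma says that horizontal oscillation controls the distance to affine functions. It needs no boundary condition.

**Lemma 1.** *Let $u$ be continuous on $\overline{B'_r}\times[0,r]$ and solve $F(D^2u)=0$ inside. Suppose $|u(x',t)-u(0,t)|\le m$ throughout. Then*
$$|u(x)-u(0)-bt|\le Cm,\qquad\text{where } b=\frac{u(0,r)-u(0,0)}r.$$

*Proof.* We may take $r=1$ and $m>0$. Put $v=u-u(0)-bt$ and $\psi=2m|x'|^2+Nmt(1-t)$, with $N$ universal and so large that $M^+(D^2\psi)<0$.

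The maximum of $v-\psi$ is not attained in the interior. It is not attained where $|x'|=1$, because the value at $(0,t)$ is larger. So it is attained where $t\in\{0,1\}$, and there $v-\psi\le m$. Thus $v\le Cm$. The same argument applies to $-u$. ∎

The next lemma replaces the comparison principle. We write $H[\zeta]=H\zeta\cdot\zeta$.

**Lemma 2.** *Let $u\in\mathcal D_q(Q_r)$. Suppose*
$$u(x',t)-u(y',t)-\Phi(x',y',t)$$
*has a local maximum at $\bar z=(\bar x',\bar y',\bar t)$, and $\Phi$ is $C^2$ near $\bar z$. Assume that $p_1=D_{x'}\Phi(\bar z)$ and $p_2=-D_{y'}\Phi(\bar z)$ both differ from $q$.*

*(a) In the one-sided setting with $\bar t=0$, we have $\Phi_t(\bar z)\ge0$.*

*(b) In all other cases there is a symmetric matrix $Z$ with $M^+(Z)\ge0$ such that, for all $\xi\in\mathbb R^n$ and $e\in\mathbb R^{n-1}$,*
$$Z[\xi]\le D^2\Phi(\bar z)[(\xi',\xi',\xi_n)],\qquad Z[(e,0)]\le D^2\Phi(\bar z)[(e,-e,0)].$$

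*Proof.* (a) Suppose $\Phi_t(\bar z)=-2\sigma<0$. Put
$$U_1(x',t)=u(x',t)-u(\bar x',0)-p_1\cdot(x'-\bar x'),$$
and define $U_2(y',t)$ in the same way from $\bar y'$ and $p_2$. By Taylor's formula there are $K,s>0$ such that
$$U_1(x',t)-U_2(y',t)\le K|x'-\bar x'|^2+K|y'-\bar y'|^2-\sigma t$$
whenever $|x'-\bar x'|$, $|y'-\bar y'|$ and $t$ are at most $s$. Define
$$a(t)=\max_{|x'-\bar x'|\le s}\big(U_1-2K|x'-\bar x'|^2\big),\qquad b(t)=\min_{|y'-\bar y'|\le s}\big(U_2+2K|y'-\bar y'|^2\big).$$
These functions are continuous, $a(0)=b(0)=0$, and $a-b\le-\sigma t$. At $t=0$ the extrema are attained only at the centres. So for small $t$ they are attained inside the balls.

If $\phi(t)$ touches $a$ from above at a small $t>0$, then $\phi(t)+2K|x'-\bar x'|^2$ touches $U_1$ from above at an interior point. The equation gives $\phi''\ge-CK$ there. Hence $a+CKt^2$ is convex for small $t\ge 0$. Likewise $b-CKt^2$ is concave.

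Therefore the right derivatives $a'(0)\in[-\infty,\infty)$ and $b'(0)\in(-\infty,\infty]$ exist, and $a'(0)\le b'(0)-\sigma$. So $a'(0)<0$ or $b'(0)>0$.

In the first case $a(t)\le-ct$ for some $c>0$ and all small $t$. Then
$$u(\bar x',0)+p_1\cdot(x'-\bar x')+2K|x'-\bar x'|^2-ct$$
touches $u$ from above at $(\bar x',0)$. Since $p_1\ne q$, this contradicts the definition of $\mathcal D_q$. The second case is symmetric.

(b) Add $|z-\bar z|^4$ to $\Phi$, so that the maximum is strict. As $\varepsilon\to0$, the function
$$u(x',t)-u(y',s)-\Phi(x',y',t)-(t-s)^2/\varepsilon$$
has local maxima converging to $(\bar x',\bar t,\bar y',\bar t)$. Let $H$ be the Hessian of $\Phi+(t-s)^2/\varepsilon$ at such a point. Apply the theorem of sums with parameter $\mu$ so small that $\mu\|H\|^2\le\varepsilon$. It gives matrices $X$ and $Y$, in the closed superjet and subjet of $u$, with
$$X[\xi]-Y[\zeta]\le H[(\xi,\zeta)]+\varepsilon(|\xi|^2+|\zeta|^2).$$

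The tangential slopes of these jets tend to $p_1$ and $p_2$, so they differ from $q$ for small $\varepsilon$. Hence $F(X)\ge0\ge F(Y)$, and $M^+(X-Y)\ge0$.

Take $\zeta=\xi$, and then $\xi=-\zeta=(e,0)$. In both cases the term $(t-s)^2/\varepsilon$ contributes nothing. So $X-Y$ satisfies the required inequalities up to $o(1)$. It is bounded above, and hence bounded, because $M^+(X-Y)\ge0$. Let $Z$ be a limit point. ∎

**Lemma 3.** *If $u\in\mathcal D_q(Q_1)$, then $\operatorname{Lip}'(u;Q_{1/2})\le C\operatorname{osc}'(u;Q_1)$ with $C$ universal.*

*Proof.* Normalize so that $\operatorname{osc}'(u;Q_1)\le1$. Let $L_0\ge32$ be a large universal constant. Choose $L\in\{L_0,10L_0\}$ with $|q|\notin[L/4,2L]$. This is possible because the two intervals are disjoint.

Let $\omega(s)=s-\frac23s^{3/2}$. On $(0,\frac14]$ we have $\frac12\le\omega'\le1$ and $\omega''\le-1$. Fix $x_0=(x_0',t_0)\in Q_{1/2}$ with $t_0\neq0$. Write $h=x'-y'$ and $y=(y',t)\in Q_1$, and set
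$$\Phi=L\omega(|h|)+16|y-x_0|^2\qquad\text{for }|h|\le\tfrac14,\ |y-x_0|\le\tfrac14.$$

Suppose $u(x',t)-u(y',t)-\Phi$ has a positive maximum. At that point $0<|h|<\frac14$ and $|y-x_0|<\frac14$. Also $|p_1|\in[L/2,L]$ and $|p_1-p_2|\le8$. So both slopes differ from $q$, and Lemma 2 applies.

Case (a) is impossible, because $\Phi_t=-32t_0<0$. In case (b) we get $Z\le32I$, and $Z[(e,0)]\le32-4L$ for $e=h/|h|$. Then
$$M^+(Z)\le32\Lambda(n-1)-\lambda(4L-32)<0$$
for large $L_0$, a contradiction.

Taking $y=x_0$ gives $u(x_0'+h,t_0)-u(x_0)\le L|h|$ for $|h|\le\frac14$. The case $t_0=0$ follows by continuity. ∎

**Lemma 4.** *Let $u\in\mathcal D_0(Q_2)$ with $\operatorname{Lip}'(u;Q_2)\le1$, and let $0<\eta\le\frac12$. If $|\nabla u|\le1-\eta$ on $B'_{3/2}\times\{d\}$, then*
$$\operatorname{Lip}'(u;Q_{d/2})\le1-\eta/32.$$
*In the two-sided setting, the hypothesis may instead be imposed at height $-d$.*

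*Proof.* For $y=(y',t)\in\Pi$ and $h=x'-y'$ with $|h|\le\frac14$, put
$$\Phi=|h|\,(1-\eta\chi(y))+4|h|^2.$$
Suppose $u(x',t)-u(y',t)-\Phi$ has a positive maximum. At that point $h\ne0$ and $\Phi<|h|$, so $4|h|<\eta\chi(y)$. Hence $|h|<\frac18$ and $\chi(y)>0$. By (4), $|y'|<1$ and $t>-d$. Also $t\ne d$, because at that height the increment is at most $(1-\eta)|h|\le\Phi$.

So the point is a local maximum. Its slopes satisfy
$$|p_1|=1-\eta\chi+8|h|\ge\tfrac12,\qquad|p_2-p_1|=\eta|h||\nabla\chi|\le\tfrac18.$$
Both are nonzero, so Lemma 2 applies. Case (a) is impossible, because $\Phi_t=-\eta|h|\chi_t<0$. Case (b) gives $Z\le-\eta|h|D^2\chi$, so $M^+(Z)\le-\eta|h|M^-(D^2\chi)<0$. This is also impossible.

Consequently $u(y'+h,t)-u(y',t)\le(1-\eta/32)|h|+4|h|^2$ for $y\in Q_{d/2}$. Subdividing horizontal segments removes the quadratic term. The last assertion follows by reflecting in $t$. ∎

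**Lemma 5.** *Let $\rho=d/4$. There is a universal $\theta\in(0,1)$ with the following property. If $u\in\mathcal D_0(Q_2)$ and $\operatorname{Lip}'(u;Q_2)\le1$, then there is $p\in\mathbb R^{n-1}$ such that*
$$u\in\mathcal D_p(Q_{2\rho})\qquad\text{and}\qquad\operatorname{Lip}'(u-p\cdot x';Q_{2\rho})\le\theta.$$

*Proof.* We will choose a small $\delta\in(0,d)$ and then a small $\eta$. Put $\theta=1-\eta/32$. If Lemma 4 applies, take $p=0$.

Otherwise there is a unit vector $e\in\mathbb R^{n-1}$ with $e\cdot\nabla u>1-\eta$ at some point of $B'_{3/2}\times\{d\}$. The function $1-e\cdot\nabla u$ is nonnegative and belongs to the Pucci class in $B_2'\times(0,2)$. By the Harnack inequality,
$$|\nabla u-e|^2\le2(1-e\cdot\nabla u)\le C_\delta\eta\qquad\text{in }B_1'\times[\delta,1].\tag{5}$$

Next we control the layer $0\le t\le\delta$. By Lemma 1 there is $b$ such that $v=u-u(0)-bt$ satisfies $|v|\le C$ in $Q^+_{3/2}$. For $|x'|<1$ and $0<t\le\delta$, apply Lemma 1 to $v$ in the cylinder of radius $\sqrt t$ based at $(x',0)$, with $m=\sqrt t$. This gives
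$$|v(x',t)-v(x',0)|\le C\sqrt t+\sqrt t\,\big|v(x',\sqrt t)-v(x',0)\big|\le C\sqrt\delta.$$
Hence $|v(x',t)-v(x',\delta)|\le C\sqrt\delta$ for $0\le t\le\delta$. The functions $u$ and $v$ have the same horizontal increments, so (5) yields
$$\operatorname{osc}'(u-e\cdot x';Q_1^+)\le\varepsilon:=C\sqrt\delta+2\sqrt{C_\delta\eta}.$$

In the two-sided setting, the hypothesis of Lemma 4 also fails at height $-d$. So the same bound holds in $Q_1^-$ with a unit vector $\tilde e$. Comparing the two bounds on $T_1$ gives $|e-\tilde e|\le\varepsilon$. In both settings, therefore, $\operatorname{osc}'(u-e\cdot x';Q_1)\le3\varepsilon$.

Since $u-e\cdot x'\in\mathcal D_{-e}(Q_1)$, Lemma 3 gives
$$\operatorname{Lip}'(u-e\cdot x';Q_{1/2})\le C\varepsilon\le\tfrac12,$$
once $\delta$ and then $\eta$ are fixed small enough.

Every test function touching $u$ on $T_{1/2}$ now satisfies $|\nabla\psi-e|\le\frac12$, and so $\nabla\psi\ne0$. Thus the condition on $T_{1/2}$ holds for all test functions. In particular $u\in\mathcal D_e(Q_{1/2})$, and we take $p=e$. ∎

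**Proof of Theorem 2.** Normalize so that $\operatorname{osc}'(u;Q_1)\le1$, and fix $x_0\in T_{3/4}$. By Lemma 3, $\operatorname{Lip}'(u;Q_{1/8}(x_0))\le L$ with $L$ universal.

If $|q|\le L$, put $p_0=q$. If $|q|>L$, no test function in this cylinder has slope $q$, so $u\in\mathcal D_0(Q_{1/8}(x_0))$; put $p_0=0$.

Let $r_k=\rho^k/8$. By (O1), Lemma 5 and induction, there are vectors $p_k$ with
$$u\in\mathcal D_{p_k}(Q_{r_k}(x_0)),\qquad\operatorname{Lip}'(u-p_k\cdot x';Q_{r_k}(x_0))\le2L\theta^k.$$
Choose a universal $\alpha_0\in(0,\bar\alpha)$ with $\theta\le\rho^{\alpha_0}$. Lemma 1, applied to $u-p_k\cdot x'$, shows that on each half $Q^\pm_{r_k}(x_0)$ the function $u$ is within $Cr_k^{1+\alpha_0}$ of an affine function.

Lemma 1 also gives $|u-u(0)-b^\pm t|\le C$ in $Q^\pm_{7/8}$ for suitable $b^\pm$. Applying (O4) to these functions proves the first estimate. The second follows by interpolation. ∎

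## 4. Proof of Theorem 1

As in [LZ], we regard $\Gamma$ as a perturbation of its tangent plane and do not flatten it.

Let $\mathcal C_r=B'_r\times(-r,r)$. Put $G=\mathcal C_1$ for problem (1), and $G=\mathcal C_1\cap\{t\ge\gamma(x')\}$ for problem (2). Call a solution $U$ of the problem in $G$ a *$\delta$-solution* if its data satisfy
$$|\gamma|,|f|\le\delta,\qquad|F(X,x)-F(X,0)|\le\delta|X|,\qquad|\varphi-\ell|,\ |\beta-e_n|,\ |g|\le\delta\ \text{ on }\Gamma,$$
for some affine function $\ell(x')$. No bound on $\ell$ is assumed.

Let $\mathcal P$ be the space of functions $a+p\cdot x'+bt-\kappa|t|$, where $b=0$ in the one-sided setting.

**Lemma 6.** *Let $0<\alpha<\alpha_0$. There are $C_0$, $\tau\in(0,\frac14)$ and $\delta>0$, depending only on $n,\lambda,\Lambda,\alpha$, with the following property. Suppose $U$ is a $\delta$-solution and $\kappa\in\mathbb R$ satisfies*
$$|\kappa|\,\|\gamma\|_\infty\le\delta,\qquad\big|U+\kappa|t|\big|\le1\ \text{ in }G.$$
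*Then there is $P\in\mathcal P$, with coefficients bounded by $C_0$, such that*
$$\big|U+\kappa|t|-P\big|\le\tau^{1+\alpha}\quad\text{in }G\cap\mathcal C_\tau.$$

*Proof.* Consider any sequence $U_j,\kappa_j$ satisfying the hypotheses with $\delta_j\to0$, and put $V_j=U_j+\kappa_j|t|$.

**Claim.** *There is $V\in C(Q_1)$ such that, along a subsequence, $V_j(x_j)\to V(x)$ whenever $G_j\ni x_j\to x\in Q_1$. Moreover $\|V\|_{C^{1,\alpha_0}(Q^\pm_{1/2})}$ is universally bounded.*

The claim implies the lemma. The first-order Taylor polynomials of $V$ at $0$ from the two sides agree on $\{t=0\}$. So they define $P\in\mathcal P$ with universally bounded coefficients and $|V-P|\le C_1\tau^{1+\alpha_0}$ on $\overline{Q_\tau}$, where $C_1$ is universal. Fix $\tau$ with $C_1\tau^{\alpha_0-\alpha}\le\frac12$. Then no sequence of counterexamples with $\delta_j\to0$ can exist.

We prove the claim, passing to subsequences freely.

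*Step 1: limits.* The operators $F_j(\cdot,0)$ converge locally uniformly to an elliptic $F$. By interior estimates, $V_j$ converges locally uniformly in $Q_1\setminus T_1$ to a solution $V$ of $F(D^2V)=0$. Let $V^*$ and $V_*$ be the upper and lower half-relaxed limits of $V_j$ on $Q_1$.

On $\Gamma_j$ we have $|U_j-V_j|\le\delta_j$, so $\ell_j\le1+2\delta_j$ on $B_1'$. Hence either $\ell_j$ converges to an affine function $\ell$, or $\ell_j\to-\infty$ locally uniformly in $B_1'$. In the second case we write $\ell\equiv-\infty$. We may also assume $\kappa_j\to\kappa\in[-\infty,\infty]$.

*Step 2: bounds on $\Gamma_j$ pass to the limit.* Let $x_0\in T_1$. Suppose $V_j\ge c$ on $\Gamma_j$, in a fixed neighbourhood of $x_0$, for all large $j$. We show that $V_*(x_0)\ge c$.

On $\Omega_j^\pm$, the function $w_j=U_j\pm\kappa_jt$ solves the equation and differs from $V_j$ by at most $2\delta_j$. There $\sigma:=\pm t+\delta_j$ is nonnegative. Put
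$$\psi=|x'-x_0'|^2+\sigma-N\sigma^2,$$
with $N$ so large that $M^+(D^2\psi)\le-1$. Fix a small $s>0$. For large $j$ we have $\psi\ge0$ in $\Omega_j^\pm\cap\mathcal C_s(x_0)$, and $\psi\ge s^2$ on the part of its boundary off $\Gamma_j$. Comparison gives $w_j\ge c-2\delta_j-K\psi$ in this set, where $K=(|c|+1)/s^2$. Hence $V_*(x_0)\ge c$.

Upper bounds pass to $V^*$ in the same way. Since $V_j\ge\ell_j-2\delta_j$ on $\Gamma_j$, we obtain in particular
$$V_*\ge\ell\quad\text{on }T_1.\tag{6}$$

*Step 3: $\kappa$ is finite.* The half-relaxed limits of $U_j$ are $U^*=V^*-\kappa|t|$ and $U_*=V_*-\kappa|t|$. Off $T_1$ they coincide, and we call their common value $U$.

By stability and (O2), $U_*$ satisfies the supersolution condition on $T_1$ for all test functions. Likewise $U^*$ satisfies the subsolution condition at every point of $T_1$ where $U^*>\ell$, because the approximating maximum points are not contact points.

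We show that $U^*(x_0)=U_*(x_0)$ for each $x_0\in T_1$. By (6) we may assume $U^*(x_0)>\ell(x_0)+2\sigma$ for some constant $\sigma>0$. For small $r$, let $W_r$ be either of the nonnegative functions
$$U_*-\inf_{Q_{2r}(x_0)}U_*\qquad\text{or}\qquad\sup_{Q_{2r}(x_0)}U^*-U^*$$
on $Q_{2r}(x_0)$. By semicontinuity, $W_r(x_0)\to0$ as $r\to0$. Wherever $W_r<\sigma$, it is a supersolution for $M^-$, or for the Neumann condition at boundary points in the one-sided setting.

Let $\mu_r$ be the smaller of $\sigma$ and the minimum of $W_r$ on $\overline{B'_r(x_0')}\times\{rd\}$. By (4), the function
$$W_r-\mu_r\,\chi\big((\cdot-x_0)/r\big)$$
cannot have a negative minimum on $x_0+r\Pi$. Evaluating at $x_0$ gives $\mu_r\le4W_r(x_0)\to0$. The interior Harnack inequality then gives $W_r(x_0+rde_n)\to0$.

Using both choices of $W_r$, we see that $U(x_0+rde_n)$ tends both to $U_*(x_0)$ and to $U^*(x_0)$. So these values are equal.

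Thus $U$ extends continuously to $Q_1$, and the claimed convergence holds. By (O3), $U\in\mathcal D_q(Q_1)$ with $q=\nabla\ell$, or with any $q$ if $\ell\equiv-\infty$. We have $\operatorname{osc}'(U;Q_1)\le2$, and $DV-DU$ is constant on each side. So Theorem 2 bounds $[DV]_{C^{\alpha_0}(Q_{1/2}^\pm)}$ independently of $\kappa$. Since $|V|\le1$, the claim follows.

*Step 4: $\kappa$ is infinite.* Fix $z\in B_1'$, $0<s<1-|z|$ and $K\ge4/s^2$. Put
$$\psi=K|x'-z|^2-t-Nt^2,$$
with $N$ so large that $M^+(D^2\psi)\le-1$.

Suppose $\kappa=+\infty$. Let $x_j=(x_j',t_j)$ maximize $U_j-\psi$ on $G_j\cap\overline{\mathcal C_s((z,0))}$. We have
$$U_j-\psi\le1-(\kappa_j-1-N)|t|-K|x'-z|^2,$$
while the value at $(z,\gamma_j(z))$ is at least $-1-o(1)$. Hence $t_j\to0$ and $K|x'_j-z|^2\le2+o(1)$. In particular $x_j$ is a local maximum in $G_j$.

At $x_j$ we have $F_j(D^2\psi,x_j)<f_j$. In the one-sided setting, if $x_j\in\Gamma_j$, we also have $\beta_j\cdot D\psi-g_j=-1+o(1)$. So $x_j$ must be a contact point.

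Since $U_j\ge-1-\delta_j$ on $\Gamma_j$, it follows that $\ell$ is finite. By maximality of $x_j$,
$$U_j(x)\le\ell(z)+2|\nabla\ell|K^{-1/2}+K|x'-z|^2+o(1)\qquad\text{on }\Gamma_j\cap\mathcal C_s((z,0)).$$
Step 2 gives $V^*(z,0)\le\ell(z)+2|\nabla\ell|K^{-1/2}$. Letting $K\to\infty$ and using (6), we get $V^*=V_*=\ell$ on $T_1$.

Every test function touching $V$ on $T_1$ therefore has slope $\nabla\ell$. So $V\in\mathcal D_{\nabla\ell}(Q_1)$, and Theorem 2 proves the claim.

Finally, suppose $\kappa=-\infty$. The same localization gives local minima of $U_j+\psi$ with $t_j\to0$. There $-\psi$ violates the supersolution condition, which holds at all points. So this case does not occur. ∎

**Proof of Theorem 1.** Fix a point of $\Gamma\cap B_{3/4}$. Move it to the origin, with tangent plane $\{t=0\}$.

In case (2), apply the linear map that fixes this plane pointwise and sends $\beta(0)$ to $e_n$. The new ellipticity constants depend only on $n,\lambda,\Lambda,\beta_0$. Then subtract $g(0)t$ from $u$ and $\varphi$, so that $g(0)=0$.

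Let $\alpha_1$ be the smaller of the exponents $\alpha_0$ for the old and the new ellipticity constants.

Let $\varepsilon>0$. Divide by a multiple of the sum of norms in the theorem, and dilate by a controlled factor. We may then assume that in $G$
$$|u|\le1,\qquad|f|\le\varepsilon,\qquad|F(X,x)-F(X,0)|\le\varepsilon|X|,$$
and that on $\Gamma$, for some affine $\ell(x')$,
$$|\gamma|,\ |\varphi-\ell|\le\varepsilon|x'|^{1+\alpha},\qquad|\beta-e_n|,\ |g|\le\varepsilon|x'|^\alpha.$$
With the constants of Lemma 6, put $C_2=C_0/(1-\tau^\alpha)$ and take $\varepsilon=\delta/(1+C_2)$.

We construct $P_k=a_k+p_k\cdot x'+b_kt-\kappa_k|t|\in\mathcal P$ such that
$$|u-P_k|\le\tau^{k(1+\alpha)}\ \text{ in }G\cap\mathcal C_{\tau^k},\qquad|p_k|,|b_k|,|\kappa_k|\le C_0\sum_{0\le i<k}\tau^{i\alpha}\le C_2.$$
Start with $P_0=0$. Given $P_k$, put $r=\tau^k$, $\kappa=\kappa_kr^{-\alpha}$, and
$$U(x)=r^{-1-\alpha}\big(u(rx)-a_k-rp_k\cdot x'-rb_kt\big).$$
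Then $|U+\kappa|t||\le1$. The data of $U$ are as follows.

- The operator is $r^{1-\alpha}F(r^{\alpha-1}X,rx)$, and the right side is $r^{1-\alpha}f(rx)$.
- The graph $\tilde\gamma=\gamma(r\,\cdot)/r$ satisfies $|\tilde\gamma|\le\varepsilon r^\alpha$. Hence $|\kappa\tilde\gamma|\le C_2\varepsilon$.
- On this graph, the obstacle is within $(1+C_2)\varepsilon$ of an affine function of $x'$.
- In case (2), the vector field is $\beta(rx)$ and the boundary datum is $r^{-\alpha}\big(g-(\beta-e_n)\cdot(p_k,0)\big)(rx)$. The latter is bounded by $(1+C_2)\varepsilon$.

So Lemma 6 applies and gives $P$. Setting $P_{k+1}(x)=P_k(x)+r^{1+\alpha}P(x/r)$ completes the induction.

On $\Omega^\pm\cap\mathcal C_r$, replacing $|t|$ by $\pm t$ changes $P_k$ by at most $2C_2\varepsilon r^{1+\alpha}$. So on each side, and at every scale $r$, the function $u$ is within $Cr^{1+\alpha}$ of an affine function. Now apply (O4). ∎

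## 5. Proof of Theorem 3

By Theorem 2, $u\in C^1(Q_1)$. We first check that
$$u_t\,\nabla u=0\quad\text{on }T_1.\tag{7}$$
Suppose this fails at $x_0$. After replacing $u$ by $-u$ if necessary, we have $\nabla u\ne0$ and $u_t>c>0$ in a small closed cylinder at $x_0$. For large $K$, the minimum of $u-ct+K|x'-x_0'|^2$ over this cylinder is attained on $T_1$, away from the lateral side. This gives a test function from below with $\nabla\psi=\nabla u\ne0$ and $\psi_t=c>0$, a contradiction.

Assume $u$ is not constant, and define
$$V(x',t)=(Du)(x',|t|).$$
For balls centred at a point of $T_1$ and compactly contained in $\mathcal C_1$, put
$$E(r)=r^{2-n}\int_{B_r}|DV|^2,\qquad H(r)=r^{1-n}\int_{\partial B_r}|V|^2,\qquad\mathcal N(r)=\frac{E(r)}{H(r)}.$$

**Lemma 7.** *Let $u\in C^1(Q_1)$ be nonconstant, harmonic in $\{t>0\}$, and satisfy (7). Then the positive and negative parts of each component of $V$ are subharmonic, and $V\in H^1_{\rm loc}$. Moreover $H>0$, $(\log H)'=2\mathcal N/r$, and $\mathcal N$ is nondecreasing. If $\mathcal N\equiv k$, then $V$ is homogeneous of degree $k$.*

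*Proof.* Take the centre to be the origin.

*Step 1: the first identity.* Near a point of $T_1$ where $\nabla u\ne0$, the even reflection of $u$ is harmonic, by (7). Near a point where $u_t\ne0$, the trace of $u$ is a constant $c$, and the odd reflection of $u-c$ is harmonic.

Hence each component $V_i$ is continuous, and harmonic in $\{V_i\ne0\}$. So $V_i^\pm$ are subharmonic, and they lie in $H^1_{\rm loc}$ by Caccioppoli's inequality. Also $|V|^2$ is subharmonic. If $H(r)=0$, then $V=0$ in $B_r$, and $u$ is constant by analyticity. Thus $H>0$.

Test $\Delta V_i=0$ with $\zeta(V_i^\pm-\delta)^+$, where $\zeta$ is a cutoff function, and let $\delta\to0$. This gives $\Delta|V|^2=2|DV|^2$ in distributions. Therefore
$$\int_{B_r}|DV|^2=\int_{\partial B_r}V\cdot\partial_rV\ \text{ for a.e. }r,\qquad H'=\frac{2E}r.\tag{8}$$

*Step 2: a boundary term vanishes.* Let $i,j<n$ and $\zeta\in C_c^\infty(\mathcal C_1)$. We claim that
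$$\lim_{\varepsilon\downarrow0}\int_{\{t=\varepsilon\}}\zeta\,u_t\,u_{ij}\,dx'=0.\tag{9}$$
Let $w_\delta$ be the truncation of $u_t$ to $[-\delta,\delta]$.

The function $\zeta(u_t-w_\delta)$ is supported in a compact subset of $Q_1$ on which $|u_t|\ge\delta$. Near this set, $u$ is smooth up to $T_1$ and $u_{ij}=0$ on $T_1$. So for fixed $\delta$, the contribution of $u_t-w_\delta$ to (9) tends to zero.

For the remaining part, integration by parts gives
$$\Big|\int_{\{t=\varepsilon\}}\zeta w_\delta u_{ij}\Big|=\Big|\int_{\{t>\varepsilon\}}\big(\partial_t(\zeta w_\delta)u_{ij}-\partial_j(\zeta w_\delta)u_{it}\big)\Big|\le C\|\zeta w_\delta\|_{H^1(\{t>0\})}.$$
Here $C$ is independent of $\varepsilon$ and $\delta$, by Step 1. The right side tends to zero as $\delta\to0$, because $Du_t=0$ almost everywhere on $\{u_t=0\}$. This proves (9).

*Step 3: the second identity.* The tensor
$$S_{ik}=2\,\partial_iV\cdot\partial_kV-\delta_{ik}|DV|^2$$
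is divergence free in $\{t>0\}$. For a smooth, compactly supported field $X=\zeta(|x|)x$, this gives
$$\int_{\{t>\varepsilon\}}\sum_{i,k}S_{ik}\partial_kX_i=-\int_{\{t=\varepsilon\}}\sum_iS_{in}X_i.$$

For $i<n$, the equation $u_{tt}=-\sum_{j<n}u_{jj}$ yields
$$\tfrac12S_{in}=\sum_{j<n}u_{ij}u_{jt}+u_{it}u_{tt}=\sum_{j<n}\big(\partial_j(u_tu_{ij})-\partial_i(u_tu_{jj})\big).$$
After a tangential integration by parts, (9) shows that these boundary terms tend to zero.

The term $i=n$ is bounded by $C\varepsilon\int_{\{t=\varepsilon\}\cap\operatorname{supp}X}|DV|^2$. This tends to zero along some sequence $\varepsilon\to0$, because $DV\in L^2_{\rm loc}$.

Since $V$ is even in $t$, we conclude that
$$\int\Big((2-n)\,\zeta\,|DV|^2+|x|\,\zeta'\,\big(2|\partial_rV|^2-|DV|^2\big)\Big)=0.$$
As $\zeta$ is arbitrary,
$$E'(r)=2r^{2-n}\int_{\partial B_r}|\partial_rV|^2\quad\text{for a.e. }r.\tag{10}$$

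*Step 4: monotonicity.* By (8), (10) and the Cauchy–Schwarz inequality,
$$\mathcal N'=\frac{2r^{3-2n}}{H^2}\left(\int_{\partial B_r}|\partial_rV|^2\int_{\partial B_r}|V|^2-\Big(\int_{\partial B_r}V\cdot\partial_rV\Big)^2\right)\ge0.$$
If $\mathcal N\equiv k$, equality forces $\partial_rV=c(r)V$. Then (8) gives $c(r)=k/r$. ∎

**Lemma 8.** *At every point of $\Sigma=\{x\in T_1:V(x)=0\}$ we have $\mathcal N(0+)\ge\frac12$.*

*Proof.* Take the point to be the origin. Let $k=\mathcal N(0+)$ and
$$u^{(r)}(x)=\frac{u(rx)-u(0)}{r\sqrt{H(r)}}.$$
The function $H$ associated with $u^{(r)}$ is $s\mapsto H(rs)/H(r)$. By Lemma 7 it tends to $s^{2k}$ as $r\to0$. Subharmonicity then bounds $Du^{(r)}$ locally.

By Theorem 2, a subsequence converges in $C^1_{\rm loc}(\{t\ge0\})$ to a harmonic function $w$ satisfying (7). We have $Dw(0)=0$ and $H_w(s)=s^{2k}$. Thus $k>0$, and Lemma 7 shows that $Dw$ is homogeneous of degree $k$.

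Suppose $k<\frac12$. Given $e\in\mathbb R^{n-1}$, let $v$ be the even extension of $e\cdot\nabla w$. The functions $v^\pm$ are continuous and subharmonic, vanish at the origin, and satisfy $v^+v^-=0$. By [ACF], the quantity
$$r^{-4}\int_{B_r}\frac{|Dv^+|^2}{|x|^{n-2}}\int_{B_r}\frac{|Dv^-|^2}{|x|^{n-2}}$$
is finite and nondecreasing in $r$. By homogeneity it equals $cr^{4(k-1)}$. Hence $c=0$, and $v$ does not change sign.

This holds for every $e$, so no two values of $\nabla w$ are linearly independent. After a rotation in $x'$, we have $w=w(x_1,t)$.

The function $w_{x_1}-iw_t$ is holomorphic in $z=x_1+it$, nonzero, and homogeneous of degree $k$. So it equals $Az^k$ with $A\ne0$. By (7), its square is real on the real axis. Thus $A^2$ and $A^2e^{2\pi ik}$ are both real. This is impossible for $0<k<\frac12$. ∎

**Proof of Theorem 3.** Normalize so that $\|u\|_\infty\le1$. By Theorem 2 and interior estimates, $|Du|\le C$ in $Q_{7/8}$.

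Let $z\in\Sigma\cap T_{3/4}$. Lemmas 7 and 8 give $H(r)\le Cr$ for balls centred at $z$ with $r\le\frac18$. Since $|V|^2$ is subharmonic,
$$|Du(x)|\le C|x-z|^{1/2}\quad\text{for }x\in Q_{7/8}.\tag{11}$$

Now let $x=(x',t)\in Q_{1/2}$ with $t>0$, and put $R=\min\{\frac18,\operatorname{dist}(x,\Sigma)\}$. Note that $R\ge t/4$.

The set $B_R(x)\cap T_1$ is connected or empty. By (7), it is the disjoint union of its relatively open subsets $\{\nabla u\ne0\}$ and $\{u_t\ne0\}$. So it equals one of them. Hence $u$, minus a constant, extends harmonically to $B_R(x)$ by even or odd reflection.

The gradient of this extension is bounded by $CR^{1/2}$. This follows from (11) if $R<\frac18$, and from $|Du|\le C$ if $R=\frac18$. Therefore
$$|D^2u(x)|\le CR^{-1/2}\le Ct^{-1/2}.$$
Integrating this bound along vertical and horizontal segments gives $|Du(x)-Du(y)|\le C|x-y|^{1/2}$ in $Q_{1/2}$. ∎

## References

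[AAS] A. Abbatiello, G. Andreucci, E. Spadaro, *On the nonlinear thin obstacle problem*, Rev. Mat. Iberoam. 41 (2025).

[AC] I. Athanasopoulos, L. Caffarelli, *Optimal regularity of lower dimensional obstacle problems*, Zap. Nauchn. Sem. POMI 310 (2004).

[ACF] H. W. Alt, L. Caffarelli, A. Friedman, *Variational problems with two phases and their free boundaries*, Trans. Amer. Math. Soc. 282 (1984).

[AM] J. Andersson, H. Mikayelyan, *$C^{1,\alpha}$ regularity for solutions to the $p$-harmonic thin obstacle problem*, Int. Math. Res. Not. (2011).

[C] L. Caffarelli, *Further regularity for the Signorini problem*, Comm. Partial Differential Equations 4 (1979).

[CC] L. Caffarelli, X. Cabré, *Fully Nonlinear Elliptic Equations*, AMS Colloquium Publications 43, 1995.

[CFR] M. Colombo, X. Fernández-Real, X. Ros-Oton, *Optimal regularity for the fully nonlinear thin obstacle problem*, J. Eur. Math. Soc., DOI 10.4171/JEMS/1445.

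[CIL] M. Crandall, H. Ishii, P.-L. Lions, *User's guide to viscosity solutions of second order partial differential equations*, Bull. Amer. Math. Soc. 27 (1992).

[CL] L. Caffarelli, F.-H. Lin, *Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries*, J. Amer. Math. Soc. 21 (2008).

[E] L. C. Evans, *A new proof of local $C^{1,\alpha}$ regularity for solutions of certain degenerate elliptic P.D.E.*, J. Differential Equations 45 (1982).

[F] X. Fernández-Real, *$C^{1,\alpha}$ estimates for the fully nonlinear Signorini problem*, arXiv:1603.04185.

[FH] W. Feldman, Z. Huang, *Regularity theory of a gradient degenerate Neumann problem*, arXiv:2406.06614.

[IL] H. Ishii, P.-L. Lions, *Viscosity solutions of fully nonlinear second-order elliptic partial differential equations*, J. Differential Equations 83 (1990).

[IS] C. Imbert, L. Silvestre, *$C^{1,\alpha}$ regularity of solutions of some degenerate fully non-linear elliptic equations*, Adv. Math. 233 (2013).

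[LT] G. Lieberman, N. Trudinger, *Nonlinear oblique boundary value problems for nonlinear elliptic equations*, Trans. Amer. Math. Soc. 295 (1986).

[LZ] D. Li, K. Zhang, *Regularity for fully nonlinear elliptic equations with oblique boundary conditions*, Arch. Ration. Mech. Anal. 228 (2018).

[MS1] E. Milakis, L. Silvestre, *Regularity for fully nonlinear elliptic equations with Neumann boundary data*, Comm. Partial Differential Equations 31 (2006).

[MS2] E. Milakis, L. Silvestre, *Regularity for the nonlinear Signorini problem*, Adv. Math. 217 (2008).

[RS] X. Ros-Oton, J. Serra, *The structure of the free boundary in the fully nonlinear thin obstacle problem*, arXiv:1603.09292.
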